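\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\esslim}{\operatornamewithlimits{ess\,lim}}
\newcommand{\esssup}{\operatornamewithlimits{ess\,sup}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\title{On the comparison principle for degenerate parabolic equations with continuous flux and integrable data}
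\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the comparison principle and the $L^1$-contraction property for entropy sub- and super-solutions of a nonlinear degenerate parabolic equation when one of the initial functions differs from a constant $c$ by an integrable function. The dimension is arbitrary and the flux is only continuous. The diffusion function is continuous and satisfies a Lipschitz bound at the single point $c$. In particular, a scalar conservation law with continuous flux has exactly one entropy solution for data in $L^1\cap L^\infty$, which settles a problem left open by Andreianov, B\'enilan and Kruzhkov. Integrability cannot be relaxed: uniqueness may fail for data lying in every $L^p$ with $p>1$.
\end{abstract}

\section{Introduction}

Let $\Pi=(0,+\infty)\times\R^n$. This paper deals with the Cauchy problem in $\Pi$
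\begin{equation}\label{eq}
u_t+\div_x\varphi(u)-\Delta_x g(u)=0,\qquad u(0,\cdot)=u_0\in L^\infty(\R^n),
\end{equation}
where $\varphi\in C(\R,\R^n)$ and $g\in C(\R)$ is nondecreasing. Constant $g$ is allowed and gives the conservation law
\begin{equation}\label{con}
u_t+\div_x\varphi(u)=0.
\end{equation}
Solutions are understood as in Kruzhkov \cite{Kr} and Carrillo \cite{Car}. We write $a\vee b=\max(a,b)$, $a\wedge b=\min(a,b)$, $a^+=a\vee0$, and $\chi_A$ for the indicator function of $A$.

\begin{definition}
Let $u\in L^\infty(\Pi)$ and $\nabla_xg(u)\in L^2_{loc}(\Pi,\R^n)$. We call $u$ an entropy sub-solution (e.sub-s.) of (\ref{eq}) if for all $k\in\R$
\begin{equation}\label{esub}
(u\vee k)_t+\div_x\varphi(u\vee k)-\Delta_xg(u\vee k)\le0\quad\mbox{in }\D'(\Pi),
\end{equation}
and $\esslim_{t\to0+}(u(t,\cdot)-u_0)^+=0$ in $L^1_{loc}(\R^n)$. We call $u$ an entropy super-solution (e.super-s.) if $-u$ is an e.sub-s.\ of the \emph{reflected problem}, in which $\varphi(u),g(u),u_0$ are replaced by $-\varphi(-u),-g(-u),-u_0$. An entropy solution (e.s.) is a function with both properties.
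\end{definition}

An e.s.\ exists for all bounded data (see \cite{MT,AM}) and satisfies the equation in $\D'(\Pi)$. For $n>1$ it need not be unique, as Kruzhkov and Panov showed \cite{KP}. Uniqueness is known under restrictions on the moduli of continuity of the nonlinearities, such as H\"older continuity of $\varphi$ with exponent $1-1/n$; see \cite{Be,KP,BK} for (\ref{con}) and \cite{MT,AM} for (\ref{eq}). Without such restrictions, Panov \cite[Theorems 1.1, 1.2]{Pa} proved that (\ref{eq}) has a largest e.sub-s.\ $u_+$ and a smallest e.super-s.\ $u_-\le u_+$, and that an e.sub-s.\ and an e.super-s.\ with ordered data are ordered if one of the initial functions is periodic. Anisotropic versions are given in \cite{Pa2}.

The corresponding question for integrable data was studied for (\ref{con}) by Andreianov, B\'enilan and Kruzhkov \cite{ABK}. They proved uniqueness under a monotonicity assumption on the flux and left the general case open. As far as we know, it has remained open, as has the case $g(u)=u$. Our main result answers both.

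\begin{theorem}\label{th1}
Let $n\ge1$, $\varphi\in C(\R,\R^n)$, and let $c\in\R$ be such that
\begin{equation}\label{lip}
g(u)-g(c)=O(|u-c|)\quad\mbox{as }u\to c.
\end{equation}
Let $u$ be an e.sub-s.\ and $v$ an e.super-s.\ with initial data $u_0,v_0\in L^\infty(\R^n)$. Suppose that one of $u_0,v_0$ belongs to $c+L^1(\R^n)$ or, more generally, that $u_0\wedge v_0\le w_0\le u_0\vee v_0$ for some $w_0\in c+L^1(\R^n)$. Then for a.e.\ $t>0$
\begin{equation}\label{contr}
\int_{\R^n}(u(t,x)-v(t,x))^+dx\le\int_{\R^n}(u_0(x)-v_0(x))^+dx .
\end{equation}
In particular, $u_0\le v_0$ implies $u\le v$, and the e.s.\ of (\ref{eq}) is unique whenever $u_0-c\in L^1(\R^n)$.
\end{theorem}

Condition (\ref{lip}) holds for every $c$ in the case of conservation laws and of locally Lipschitz $g$. The next theorem shows that $L^1\cap L^\infty$ is the exact class.

\begin{theorem}\label{th2}
Let $n\ge2$, and let $\Theta:[0,\infty)\to[0,\infty)$ satisfy $\Theta(0)=0$ and $\liminf_{s\to0+}\Theta(s)/s=0$. There exist a continuous flux with nondecreasing components and a bounded function $u_0\ge0$, tending to zero at infinity, such that $\int\Theta(u_0)dx<\infty$ and (\ref{con}) has two different e.s.\ with initial data $u_0$.
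\end{theorem}

For $\Theta(s)=s/\log(e+1/s)$ this gives data lying in $L^p(\R^n)$ for all $p>1$.

Integrable solutions may lose mass at infinity, and uniqueness amounts to showing that a larger nonnegative solution loses at least as much as a smaller one. This monotonicity is Theorem~\ref{thm}. Its proof rests on the fact that Minkowski addition of level sets preserves stationary entropy sub-solutions (Proposition~\ref{mink}). This operation is a familiar tool for second order equations \cite{Bo,CS,ILS}, and we borrow it from there. Maxima and semicontinuous envelopes of sub-solutions of conservation laws were used by Silvestre \cite{Si}.

\section{Preliminaries}

\subsection{Extremal solutions}
Besides the results quoted above, we take two facts from \cite{Pa}. The maximum of two e.sub-s.\ is an e.sub-s.\ for the maximum of their data \cite[Theorem 3.1]{Pa}. If a bounded sequence of e.sub-s.\ converges a.e.\ and their data converge uniformly, then the limit is an e.sub-s.\ for the limit data \cite[Proposition 2.1, Corollary 2.1]{Pa}. The following lemma is essentially known, cf.\ \cite{ABK,Pa2}.

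\begin{lemma}\label{ext}
(i) Every e.sub-s.\ satisfies $\int(u(t,x)-k)^+dx\le\int(u_0-k)^+dx$ for $k\in\R$ and a.e.\ $t$.

(ii) Let the sets $\{|u_0|>k\}$, $k>0$, have finite measure. For $\eps=2^{-j}$ let $w_\eps$ be an e.s.\ with data $u_0+\eps$. Then $w_\eps$ majorizes every e.sub-s.\ with data $u_0+\eps/2$, and $w_\eps\downarrow u_+$ as $\eps\to0$. The functions $u_\pm$ are e.s., and every e.sub-s.\ $u'$ with data $u_0'$ satisfies
\begin{equation}\label{stab}
\int(u'-u_+)^+(t,x)dx\le\int(u_0'-u_0)^+dx\quad\mbox{for a.e. }t>0.
\end{equation}
\end{lemma}

\begin{proof}
(i) The periodic e.s.\ with data $k+\sup_{e\in l\Z^n}(u_0(x+e)-k)^+$ majorizes $u\vee k$ by the periodic comparison principle, and its integral over a cell is conserved. Let $l\to\infty$.

(ii) Let $u'$ be an e.sub-s.\ with $(u_0'-2\eps/3)^+\in L^1$. By (i), applied to $u'$ and $-w_\eps$, the sets $\{u'>3\eps/4\}$ and $\{w_\eps<3\eps/4\}$ have finite measure in each layer $0<t<T$. Hence so does $\{u'>w_\eps\}$. Subtract the equation for $w_\eps$ from the inequality for $u'\vee w_\eps$. The resulting fluxes are bounded and vanish outside this set. Testing with $\psi(x/l)$, where $\psi\in C_0^\infty$ and $0\le\psi\le\psi(0)=1$, and letting $l\to\infty$, we get
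$$\int(u'-w_\eps)^+(t,x)dx\le\int(u_0'-u_0-\eps)^+dx.$$
This gives the first assertion. So $w_\eps$ decreases to an e.s.\ with data $u_0$, and (\ref{stab}) holds with this e.s.\ in place of $u_+$. Therefore it equals $u_+$. For $u_-$ use the reflected problem.
\end{proof}

\subsection{Stationary sub-solutions}
From now until the end of the proof of Theorem~\ref{thm} we work in $\R^d$, $d\ge2$, with unknown functions taking values in a fixed segment $[0,M]$. The flux $F\in C([0,M],\R^d)$ satisfies $F(0)=0$ and has modulus of continuity $\omega$. The closed ball of radius $r$ centred at $0$ is $B_r$. A \emph{cut-off} is a Lipschitz function $0\le\zeta\le1$ equal to $1$ near infinity.

To handle diffusion and approximation of the flux we need \emph{random functions}, that is, measurable functions of $x$ and of a point of a probability space. Averaging over that space is denoted by $\av{\cdot}$. This is a form of DiPerna's measure-valued solutions \cite{Di}. Functions are nonrandom unless stated otherwise.

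\begin{lemma}\label{kato}
Let $v,f$ be random and $y,f'$ nonrandom, with $f,f'$ real-valued and locally bounded, and let $\nu,\nu'\ge0$ be Radon measures. Suppose that in an open set $\div\av{F(v\vee k)}\le\nu+\av{f\chi_{v>k}}$ for all $k$. Then the following holds in this set.

(i) If $f,f'\ge0$ and $\div F(y\vee k)\le\nu'+f'\chi_{y>k}$ for all $k$, then
$$\div\av{F(v\vee y)}\le\nu+\nu'+\av{(f\chi_{v\ge y})\vee(f'\chi_{y\ge v})}.$$

(ii) If $\div F(y\wedge k)\ge f'\chi_{y<k}$ for all $k$, then
$$\div\av{F(v\vee y)-F(y)}\le\nu+\av{(f-f')\chi_{v>y}+(f-f')^+\chi_{v=y}}.$$
\end{lemma}

\begin{proof}
This is Kruzhkov's doubling of variables. Take $k=y(z)$ in the inequality for $v(x)$ and $k=v(x)$ in the inequality for $y(z)$, and average the latter. In (ii) use $F(v\vee y)-F(y)=F(v)-F(v\wedge y)$. Add the inequalities and test with $\psi(x)\delta_r(x-z)$, where $\delta_r$ is a mollifier. Apart from the measures, the right-hand sides are the averages of
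$$f(x)\chi_{v(x)>y(z)}+f'(z)\chi_{y(z)>v(x)}\quad\mbox{and}\quad(f(x)-f'(z))\chi_{v(x)>y(z)},$$
respectively. They are bounded by the expressions in the statement, which are upper semicontinuous in $(y,f')$. As a.e.\ $x$ is a Lebesgue point of $(y,f')$, we may let $r\to0$.
\end{proof}

Let $S(x,\xi)\ge0$ be locally bounded, measurable in $x$ and continuous in $\xi$. We call $y$ a \emph{sub-solution with source $S$} in an open set if there
$$\div F(y\vee k)\le S(x,y)\chi_{y>k}\quad\mbox{for all }k\in[0,M].$$
If no source is mentioned, $S=0$. This class is closed under a.e.\ convergence (pass to the limit at levels $k'>k$, then let $k'\downarrow k$). By Lemma~\ref{kato}(i), applied to $v\vee k$ and $y\vee k$, it is closed under maxima, hence under countable suprema.

Put $y^*(x)=\lim_{r\to0}\esssup_{x+B_r}y$, and call $y$ \emph{regular} if $y=y^*$ everywhere. The function $y^*$ is regular and upper semicontinuous, and $y\le y^*$ a.e. By continuity of translations in $L^1_{loc}$, for any open set $O$ and a.e.\ $x$
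\begin{equation}\label{rat}
\esssup_{h\in O}y(x+h)=\sup_{h\in O\cap\mathbb{Q}^d}y(x+h).
\end{equation}
Let $y$ be regular and let $\mathcal T$ be a compact family of maps $Tx=\alpha x+h$ with $\alpha>0$. Then $\max_{T\in\mathcal T}y(Tx)$ is regular. By (\ref{rat}) it is a.e.\ the limit, as $r\to0$, of countable suprema of functions $y(Tx+h')$ with $|h'|<r$. So it is a sub-solution with a given continuous source if all the $y\circ T$ are. In the same way, $y^*$ is a sub-solution with a given continuous source if $y$ is. We use these facts without further comment.

We also use the classical resolvent (\cite{Cr} for smooth $F$, and \cite{Be,ABK} for continuous $F$). For $\lambda>0$ and a constant $a$ there is a map $J$ of $a+L^1\cap L^\infty$ into itself such that
$$\inf f\le Jf\le\sup f,\qquad\int(Jf_1-Jf_2)^+dx\le\int(f_1-f_2)^+dx,$$
and $y=Jf$ is an entropy solution of $\div F(y)=f'$, where $f'=(f-y)/\lambda$. This means that $\div F(y\vee k)\le f'\chi_{y>k}$ and $\div F(y\wedge k)\ge f'\chi_{y<k}$ for all $k$.

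\begin{lemma}\label{exist}
Let $L$ be a measurable function tending to zero at infinity, and let $\kappa\ge0$ be bounded, measurable and compactly supported. There is a sub-solution $q\le L$ in $\R^d$, with source $\kappa(L-q)^+$, that has the following property. If $w\le L$ is random, $\div\av{F(w\vee k)}\le\nu$ in an open set $O$ for all $k$ with $\nu\ge0$, and $\zeta$ is a cut-off supported in $O$, then
\begin{equation}\label{bal}
\int\zeta\kappa\av{(w-q)^+}dx\le\int\zeta\,d\nu+\int\av{\omega((w-q)^+)}|\nabla\zeta|dx.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=2^{-j}<M$ satisfy $\lambda\kappa\le1$. Put $\bar L=L\vee\lambda$ and take $J$ with $a=\lambda$. Define
$$z_0=\bar L,\qquad y_i=J\bigl(z_i+\lambda\kappa(\bar L-z_i)\bigr),\qquad z_{i+1}=y_i\wedge\bar L .$$
The iteration preserves order, so $y_i$ decreases to some $y^j\ge\lambda$. This limit is an entropy solution of
\begin{equation}\label{pen}
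\div F(y^j)=\kappa(L-y^j)^+-\lambda^{-1}(y^j-\bar L)^+ .
\end{equation}
The contraction property, applied with the constant $f_2=\lambda$, gives $\int(y^j-\bar L)^+\le2^{-j}M\int\kappa$. Hence $q=\limsup_jy^j\le L$ a.e. Like all the $y^j$, the function $q$ is a sub-solution with source $\kappa(L-q)^+$.

Fix $j$. If $q\le z_i$, then Lemma~\ref{kato}(ii) gives
$$\div\bigl(F(q\vee y_i)-F(y_i)\bigr)\le-(q-y_i)^+/\lambda.$$
The field on the left has compact support, so $q\le y_i$ and $q\le z_{i+1}$. By induction $q\le y^j$. Therefore $y^j\to q$ a.e.

The last term of (\ref{pen}) vanishes where $w\ge y^j$. So Lemma~\ref{kato}(ii) gives
$$\div\av{F(w\vee y^j)-F(y^j)}+\kappa\av{(w-y^j)^+}\le\nu\quad\mbox{in }O.$$
This field also vanishes near infinity. Test with $\zeta$ and let $j\to\infty$.
\end{proof}

\subsection{Minkowski sums}
A unit vector $p$ is an \emph{outer normal} to a set $A$ at $x_0\in A$ if $p\cdot(x-x_0)\le o(|x-x_0|)$ as $A\ni x\to x_0$.

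\begin{lemma}\label{loc}
Let $y$ be a regular sub-solution with constant source $\eps\ge0$ near $x_0$, and let $b=y(x_0)>0$.

(i) If $0<k<b$ and $p$ is an outer normal to $\{y\ge k\}$ at $x_0$, then $p\cdot F(k)\le p\cdot F(b)$.

(ii) If $F\in C^1$ and $\delta>0$, then for all small $t>0$ the ball $x_0-tF'(b)+B_{\delta t}$ contains a point where $y\ge b-\eps t$.
\end{lemma}

\begin{proof}
(i) For small $r$ the functions
$$k\vee\max\{\,y(x_0+r(x+h)):\ |h|\le1,\ p\cdot h\ge0\,\}$$
are sub-solutions with source $\eps r$ in $|x|<1$. As $r\to0$ they tend to $b$ where $p\cdot x<0$ (take $h=-x$), and to $k$ where $p\cdot x>0$. This step function is thus a sub-solution, which gives the inequality.

(ii) Choose $\sigma\in(0,b)$ with $|F'(\xi)-F'(b)|\le\delta/2$ for $|\xi-b|\le\sigma$, and a neighbourhood of $x_0$ where $y\le b+\sigma$. If the assertion fails for a small $t$, then $y\le k$ on that ball for some $k\in(b-\sigma,b-\eps t)$. The function $z(s,x)=(y(x)-k-\eps s)^+$ satisfies $z_s+\div(za)\le0$ near $x_0$, with a field $a$ such that $|a-F'(b)|\le\delta/2$. So its integral over the ball $x_0+(s-t)F'(b)+B_{\delta(t-s/2)}$ does not increase for $0\le s\le t$. It is zero at $s=0$. Hence $y\le k+\eps t<b$ a.e.\ near $x_0$, contrary to regularity.
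\end{proof}

If $X$ is upper semicontinuous and tends to zero at infinity, its level sets $X_\xi=\{X\ge\xi\}$, $0<\xi\le M$, are compact. Square brackets will denote operations on level sets: for $\lambda,\mu>0$, the function $[\lambda X+\mu Y]$ has level sets $\lambda X_\xi+\mu Y_\xi$. Compact sets are allowed as summands. Thus
\begin{gather*}
[X+Y](x)=\max_zX(z)\wedge Y(x-z),\\
[\lambda X](x)=X(x/\lambda),\qquad[X+A](x)=\max_{h\in A}X(x-h).
\end{gather*}
These operations preserve regularity.

Let $\cS$ be the class of regular functions $X$ that tend to zero at infinity and are sub-solutions in the open set $\{X<\eta_0\}$ for some $\eta_0\in(0,M]$, called a \emph{threshold}. Maxima, dilations and addition of compact sets preserve $\cS$ and the threshold.

\begin{proposition}\label{mink}
If $X,Y\in\cS$ have threshold $\eta_0$, then $[X+Y]\in\cS$ with threshold $\eta_0$.
\end{proposition}

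\begin{proof}
\emph{Step 1.} Let $F\in C^1$. Let $X,Y$ be regular and compactly supported, and let them be sub-solutions with constant source $\eps$ in $\{X<\eta_0\}$ and $\{Y<\eta_0\}$, respectively. We show that $Z=[X+Y+B_r]$, $r>0$, satisfies
\begin{equation}\label{m1}
\div F(Z\vee k)\le\eps\quad\mbox{in }\{Z<\eta_0\}.
\end{equation}
Let $0<b=Z(x)<\eta_0$. Then $x=x_1+x_2+h$ with $|h|\le r$ and, say, $X(x_1)=b\le Y(x_2)$. Since $Z\ge X(\cdot-x_2-h)\wedge b$, both conclusions of Lemma~\ref{loc} pass from $X$ at $x_1$ to $Z$ at $x$.

Each $Z_\xi$ is the $r$-neighbourhood of a compact set, so its perimeter is at most $d|Z_\xi|/r$. Thus $Z\in BV$, and $\Gamma=\{(x,\xi):0<\xi\le Z(x)\}$ has finite perimeter; see \cite{AFP} for the $BV$ calculus used below. Every point of $Z_\xi$ lies in a ball of radius $r$ contained in $Z_\xi$, and every point $(x,\xi)\in\Gamma$ lies in the product of such a ball and $(0,\xi]$. This has two consequences. First, $Z(x)$ is everywhere the approximate upper limit of $Z$. Second, if $Z_\xi$ or $\Gamma$ blows up to a half-space at one of its points $z$, then the normal $N$ of that half-space is an outer normal in our sense. Indeed, if points $z_i\to z$ of the set satisfied $N\cdot(z_i-z)\ge\gamma|z_i-z|>0$, the set would fill a fixed fraction of the balls with centres $z_i$ and radii $\gamma|z_i-z|$, which lie in the exterior half-space.

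Let $(p,\tau)$, $\tau\ge0$, be the outer normal on the reduced boundary $\partial^*\Gamma$. The measure $\div F(Z\vee k)$ is the projection to $\R^d$ of $-\chi_{\xi>k}F'(\xi)\cdot p\,\cH^d|_{\partial^*\Gamma}$. The projection of $\chi_{\xi>k}\tau\,\cH^d|_{\partial^*\Gamma}$ is at most Lebesgue measure. If $Z$ is approximately continuous at $x$, $Z(x)<\eta_0$ and $(x,\xi)\in\partial^*\Gamma$ with $\xi>0$, then $\xi=Z(x)$, and Lemma~\ref{loc}(ii) yields $-F'(\xi)\cdot p\le\eps\tau$. This proves (\ref{m1}) off the set of approximate discontinuity.

At $\cH^{d-1}$-a.e.\ point $x$ of that set, $Z$ has traces $a<b=Z(x)$ and a normal $p$ pointing to the side of $a$. It is an outer normal to $Z_\xi$ for $a<\xi<b$. If $b<\eta_0$, the density $p\cdot(F(a\vee k)-F(b\vee k))$ of our measure is therefore nonpositive by Lemma~\ref{loc}(i). So (\ref{m1}) holds.

\emph{Step 2.} Now let $F$ be continuous. We may assume $X,Y\le\eta_0$. We may also assume compact supports: replace $X,Y,F$ by $(X-a)^+$, $(Y-a)^+$, $F(a+\cdot)-F(a)$, and let $a\to0$ at the end. Take smooth $F_j\to F$ uniformly, with moduli of continuity at most $\omega$. Fix $r,\eps>0$.

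Let $w=X(x+h)$, where $h$ is random with a smooth density that is positive exactly for $|h|<r$. Outside $X_{\eta_0}+B_r$ we have $\div\av{F_j(w\vee k)}\le\nu_j$, where $\nu_j$ has density $C_r\|F_j-F\|_\infty$ on $\supp X+B_r$ and vanishes elsewhere. Put $A=X_{\eta_0}+B_{2r}$ and $L=[X+B_r]$. Apply Lemma~\ref{exist} to $F_j$, with $\kappa=j$ on $A$, $\kappa=\eps/M$ on $\supp L\setminus A$, and $\kappa=0$ elsewhere. Let $q_j$ be the resulting function. For a cut-off $\zeta$ that vanishes near $X_{\eta_0}+B_r$ and equals $1$ off $A$, (\ref{bal}) gives
$$\frac{\eps}{M}\int_{\R^d\setminus A}\av{(w-q_j)^+}dx\le\nu_j(\R^d)+\int_A\sup_{0\le s\le M}\bigl(\omega(s)|\nabla\zeta|-js\zeta\bigr)dx\mathop{\longrightarrow}_{j\to\infty}0.$$
The function $X^j=q_j^*\vee\eta_0\chi_A$ satisfies the hypotheses of Step~1 for $F_j$. Moreover $X^j\le[X+B_{2r}]$ and $\av{(w-X^j)^+}\to0$ in $L^1$. As $X$ is regular, it follows that $\liminf_j\max_{x+B_{r/2}}X^j\ge X(x)$ for every $x$.

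Construct $Y^j$ in the same way and put $Z^j=[X^j+Y^j+B_r]$. Then
$$[X+Y]\le\liminf_jZ^j,\qquad Z^j\le[X+Y+B_{5r}],$$
and the last function decreases to $[X+Y]$ as $r\to0$. Write (\ref{m1}) for $F_j,Z^j$ and test it with a function supported in $\{[X+Y]<\eta_0\}$, which is allowed for small $r$. Letting $j\to\infty$ and then $r,\eps\to0$ completes the proof.
\end{proof}

\subsection{The flux at infinity}
Let $\cX$ be the class of random functions $v$ that tend to zero uniformly as $|x|\to\infty$ and satisfy, outside some ball,
$$\div\av{F(v\vee k)}\le\nu_v\quad\mbox{for all }k\in[0,M],$$
with a \emph{finite} measure $\nu_v\ge0$. Clearly $\cS\subset\cX$. Put $m_k=\nu_v-\div\av{F(v\vee k)}\ge0$. For $k>0$ the field $F(v\vee k)$ is constant near infinity. So for every cut-off $\zeta$ vanishing near that ball
\begin{equation}\label{mk}
\int\zeta\,dm_k=\int\zeta\,d\nu_v+\int\av{F(v\vee k)}\cdot\nabla\zeta\,dx .
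\end{equation}
Letting $k\to0$ shows that $m_0$, and hence $\div\av{F(v)}$, is a finite measure near infinity. Therefore the limit
$$\Phi(v)=\lim\int\av{F(v)}\cdot\nabla\zeta\,dx$$
exists along cut-offs vanishing on larger and larger balls. By (\ref{mk}), $\Phi(v)\ge0$. The number $\Phi(v)$ depends only on $v$ near infinity. It is invariant under translations, and $\Phi(v(\cdot/\lambda))=\lambda^{d-1}\Phi(v)$. If $\div\av{F(v)}\le\nu$ near the support of a cut-off $\zeta$, with $\nu\ge0$, then testing with a difference of two cut-offs gives
\begin{equation}\label{up}
\Phi(v)\le\int\av{F(v)}\cdot\nabla\zeta\,dx+\int\zeta\,d\nu .
\end{equation}

\begin{lemma}\label{val}
Let $v,y\in\cX$, with $y$ nonrandom. Then $v\vee y$ and $v\wedge y$ belong to $\cX$, and
\begin{equation}\label{add}
\Phi(v\vee y)+\Phi(v\wedge y)=\Phi(v)+\Phi(y).
\end{equation}
If $y_j\in\cS$ are sub-solutions outside a common ball and $y_j\to y$ a.e., then
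\begin{equation}\label{usc}
\limsup_j\Phi(v\vee y_j)\le\Phi(v\vee y).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{kato}(i) gives $v\vee y\in\cX$, with the measure $\nu_v+\nu_y$. Next, $\div\av{F(v\wedge k)}=m_k-m_0\ge-m_0$, and likewise for $y$. Apply Lemma~\ref{kato}(i) to $M-v$, $M-y$ and the flux $F(M)-F(M-\cdot)$. It shows that near infinity $-\div\av{F(v\wedge y\wedge k)}$ is bounded above by a finite measure independent of $k$. Now the identity
$$F((v\wedge y)\vee k)=F(v)+F(y)-F(v\vee y)-F(v\wedge y\wedge k)+F(k)$$
gives $v\wedge y\in\cX$ and, for $k=0$, formula (\ref{add}). For (\ref{usc}), write (\ref{up}) for $v\vee y_j$ with $\nu=\nu_v$, let $j\to\infty$, and then let $\zeta$ vanish on larger and larger balls.
\end{proof}

\begin{lemma}\label{mass}
Let $w\in\cX$, let $L\ge w$ tend to zero at infinity, and let $\delta>0$. Suppose that a cut-off $\zeta$ vanishes on a large enough ball and that $\eta>0$ is small enough, depending on $\zeta$. Let $\kappa$ be any function as in Lemma~\ref{exist} such that $w\ge\eta$ where $\kappa>0$. Then there is a sub-solution $q\le L\wedge\eta$ in $\R^d$, with source $\kappa(\eta-q)^+$, such that
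\begin{equation}\label{src}
\int\zeta\kappa(\eta-q)dx\le\Phi(w)+\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $m_k$ correspond to $w$. For $k\le\eta$ we have $\div\av{F((w\wedge\eta)\vee k)}=m_\eta-m_k\le m_\eta$. Apply Lemma~\ref{exist} to $L\wedge\eta$ and $w\wedge\eta$. The left side of (\ref{src}) is at most $\int\zeta\,dm_\eta+\omega(\eta)\|\nabla\zeta\|_1$. By (\ref{mk}), as $\eta\to0$ this tends to $\int\zeta\,d\nu_w+\int\av{F(w)}\cdot\nabla\zeta\,dx$. This is less than $\Phi(w)+\delta$ if $\zeta$ vanishes on a large ball.
\end{proof}

A nonempty compact set $A$ \emph{separates $v$ from $w$ at level $\eta$} if $v\le\eta$ outside $A$ and $w\ge\eta$ in a neighbourhood of $A$. A set $A$ is \emph{star-shaped} with respect to a closed ball $B$ if $\mu A+(1-\mu)B\subset A$ for $0\le\mu\le1$. A function is star-shaped if its level sets are.

\begin{lemma}\label{sep}
Let $v,w\in\cX$ and $w\le L$, where $L$ is upper semicontinuous and tends to zero at infinity. Suppose that $v$ is separated from $w$ at all small levels. Then for each $\delta>0$ there is $U\in\cS$ such that $U\le L$ and
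$$\Phi(v\vee U)\le\Phi(w)+4\delta.$$
If $L$ and the separating sets are star-shaped with respect to a ball $B$, then $U$ can be chosen star-shaped with respect to $B$.
\end{lemma}

\begin{proof}
Choose $\zeta$ and $\eta$ as in Lemma~\ref{mass}, with $\zeta$ vanishing near the ball associated with $v$, $\int\zeta\,d\nu_v\le\delta$, and $\omega(\eta)\|\nabla\zeta\|_1\le\delta$. Let $A$ separate at level $\eta$, with $w\ge\eta$ on $A+B_r$. Then $L\ge\eta$ on $A+B_r$. Put
$$D(x)=\dist(x,A),\qquad\bar\kappa=j(1/D-1/r)^+,\qquad\kappa=\bar\kappa\wedge(2j/r),$$
so that $\kappa=\bar\kappa$ where $D\ge r/3$. Let $q$ be given by Lemma~\ref{mass}. Set $V=q^*$ in the general case, and
$$V=\sup_{0<\mu\le1}[\mu q^*+(1-\mu)B]$$
in the star-shaped case. Then $q\le V\le L\wedge\eta$, and $V$ is a sub-solution with source $\bar\kappa(\eta-V)^+$ outside $A$. To check this in the second case, let $Tx=b+(x-b)/\mu$ with $b\in B$. Since $A$ is star-shaped, $D(Tx)\ge D(x)/\mu$, and so $\mu^{-1}\bar\kappa(Tx)\le\bar\kappa(x)$.

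Put $U=V\vee\eta\chi_{A+B_r}$. It is regular, because for each $\xi>0$ small values of $\mu$ do not affect $U\vee\xi$. So $U\in\cS$ with threshold $\eta$, $U\le L$, and $U$ is star-shaped when required.

Let $\zeta_1$ be a cut-off equal to $0$ for $D\le r/3$ and to $1$ for $D\ge2r/3$. Outside $A$ we have $q\le v\vee V\le\eta$. Apply Lemma~\ref{kato}(i) and (\ref{up}) to $v\vee V$ and the cut-off $\zeta\zeta_1$, subtracting the constant $F(\eta)$ from the flux. This gives
$$\Phi(v\vee U)=\Phi(v\vee V)\le2\delta+\int\zeta\omega(\eta-q)|\nabla\zeta_1|dx+\int\zeta\kappa(\eta-q)dx .$$
The last integral is bounded by (\ref{src}). Since $\kappa\ge j/(2r)$ on $\supp\nabla\zeta_1$, the same bound shows that the first integral tends to zero as $j\to\infty$. It remains to take $j$ large.
\end{proof}

We say that $L\in\cS$ is \emph{of convex type} if all the $L_\xi$ are convex and $L_M$ has interior points.

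\begin{lemma}\label{cvx}
Let $L$ be of convex type, with threshold $\eta_0$.

(i) For $0<\eta<\eta_0$ the truncation $L^{(\eta)}=L\chi_{L_\eta}$ belongs to $\cS$, with threshold $\eta_0$.

(ii) Let $w\in\cX$. If $w\le L$ near infinity, then $\Phi(w)\le\Phi(L)$. If $w\ge L$, then $\Phi(w)\ge\Phi(L)$.
\end{lemma}

\begin{proof}
We begin with a one-dimensional observation. Let $|p|=1$. Let $q$ tend to zero at infinity and be a sub-solution in $\{p\cdot x>s_0\}$ with source $S(p\cdot x,q)$, where $S$ is nonincreasing in its first argument. Put $\theta(s)=\esssup_{p\cdot x>s}q$. By (\ref{rat}), $\theta(p\cdot x)$ is a sub-solution with the same source. Integrating and using right continuity of $\theta$, we get for $s\ge s_0$ and all $k$
\begin{equation}\label{half}
p\cdot F(k)\le p\cdot F(\theta(s)\vee k)+\int_s^\infty S(\sigma,\theta(\sigma))d\sigma .
\end{equation}
We may assume that $0$ is interior to $L_M$. Let $\gamma$ be the gauge of $L_\eta$.

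(i) Let $x\in\partial L_\eta$ with $b=L(x)<\eta_0$, and let $p$ be an outer normal to $L_\eta$ at $x$. Take $q=L$ and $a=\theta(p\cdot x)\le\eta\le b$. By (\ref{half}), $p\cdot F(k)\le p\cdot F(a)$ for $k\le a$. By Lemma~\ref{loc}(i) and continuity, $p\cdot F(k)\le p\cdot F(b)$ for $a\le k\le b$. So $p\cdot(F(b\vee k)-F(k))\ge0$ for all $k$.

Multiply the field $F(L\vee k)-F(k)$ by $1\wedge((1-\gamma)^+/\delta)$ and let $\delta\to0$. Since $L(\mu x)\to L(x)$ as $\mu\uparrow1$, we obtain in $\{L<\eta_0\}$
$$\div F(L^{(\eta)}\vee k)\le-p\cdot\bigl(F(L\vee k)-F(k)\bigr)\cH^{d-1}|_{\partial L_\eta}\le0 .$$

(ii) We have $\Phi(w)=\Phi(w\vee L^{(\eta)})$. By (i) and (\ref{usc}) this is at most $\Phi(w\vee L)$, which proves the first assertion.

Now let $w\ge L$. For a convex body $A$ with outer normal $p$ put
$$P_\eta(A)=\int_{\partial A}h_\eta(p)\,d\cH^{d-1},\qquad h_\eta(p)=\max_{k\le\eta}p\cdot(F(k)-F(\eta))\in[0,\omega(\eta)].$$
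This functional is continuous under Hausdorff convergence of convex bodies. Taking $\zeta=1\wedge((\gamma-1-\delta)^+/\delta)$ in (\ref{up}) and letting $\delta\to0$ gives $\Phi(L)\le P_\eta(L_\eta)$.

Fix $\delta,\zeta,\eta$ as in Lemma~\ref{mass}, applied with any majorant of $w$ tending to zero. Let $\zeta=1$ outside $B_R$. Take a convex polytope $A\subset L_\eta$ with interior points, and let $q_j$ correspond to $\kappa=j\chi_A$. Consider a facet of $A$ with outer normal $p$, lying in the plane $p\cdot x=s_1$. For $\tau>0$ and $k\le\eta$, (\ref{half}) gives
$$I_j:=j\int_{s_1-\tau}^{s_1}(\eta-\theta_j(s))ds\ge p\cdot\bigl(F(k)-F(\theta_j(s_1-\tau)\vee k)\bigr).$$
Along any subsequence on which $I_j$ is bounded, $\theta_j(s_1-\tau)\to\eta$, because $\theta_j$ is nonincreasing. Hence $\liminf I_j\ge h_\eta(p)$.

Choose compact subsets of the relative interiors of the facets, disjoint from $B_R$. For small $\tau$ the inner prisms of height $\tau$ over them are disjoint and lie in $A\setminus B_R$. Integrate over these prisms in (\ref{src}), use $q_j\le\theta_j(p\cdot x)$ a.e., and let $j\to\infty$. By convexity $\cH^{d-1}(\partial A\cap B_R)\le\cH^{d-1}(\partial B_R)$, so
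$$\Phi(w)+\delta\ge P_\eta(A)-\omega(\eta)\cH^{d-1}(\partial B_R).$$
Let $A\to L_\eta$, then $\eta\to0$, and finally $\delta\to0$.
\end{proof}

\section{Main results}

\begin{theorem}\label{thm}
If $v,w\in\cX$ and $v$ is separated from $w$ at all small levels, then $\Phi(v)\le\Phi(w)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{sep} it suffices to prove $\Phi(v)\le\Phi(v\vee Q)$ for every $Q\in\cS$. By (\ref{add}) this means $\Phi(v\wedge Q)\le\Phi(Q)$. So we assume $v\le Q$ and prove
\begin{equation}\label{goal}
\Phi(v)\le\Phi(Q).
\end{equation}
Replacing $Q$ by $Q\vee M\chi_{B_1}$, we may assume that all the $Q_\xi$ contain $B_1$.

\emph{Step 1. A convex majorant.} Define $K$ by $K_\xi=\conv Q_\xi+B_1$. By Proposition~\ref{mink}, the functions $[m^{-1}(Q+\dots+Q)+B_1]$, with $m$ copies of $Q$, lie in $\cS$ and have a common threshold. They do not exceed $K$. They converge to $K$ a.e., since the Minkowski means of a compact set converge to its convex hull. Thus $K\in\cS$ is of convex type, and $Q\le K$.

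The gauge of the symmetric convex set $\bigcup_\xi(K_\xi-K_\xi)$ is a seminorm. Let $H$ be its kernel and $\pi$ the orthogonal projection onto $H^\perp$. There is $\rho>0$ such that
\begin{equation}\label{rho}
|\pi x|\le\rho\quad\mbox{for all }\xi>0\mbox{ and }x\in K_\xi .
\end{equation}
Moreover, for every compact $D\subset H$ there is $h\in\R^d$ such that
\begin{equation}\label{big}
h+D\subset K_\xi\quad\mbox{for all small }\xi .
\end{equation}
Indeed, let $e_1,\dots,e_m$ be a basis of $H$ and $l>0$. For small $\xi$ the set $K_\xi$ contains translates of all the segments $[0,mle_i]$. Hence it contains their Minkowski mean, which is a translate of $\sum_i[0,le_i]$.

Put $B=B_{10\rho}$ and $G^\lambda=[B+\lambda K]$ for $\lambda>0$. These functions are of convex type and star-shaped with respect to $B$.

\emph{Step 2. Star-shaped sub-solutions.} Let $U\in\cS$ be star-shaped with respect to $B$, with $U\le G^2$. Let $z\in\cX$ satisfy $G^\lambda\le z\le G^\lambda\vee K$ for some $\lambda>0$. We claim that
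\begin{equation}\label{star}
\Phi(z)\le\Phi(z\vee U).
\end{equation}
Put $E=[\{b\in B:|\pi b|\ge5\rho\}+3K]\in\cS$, with $E=0$ if $H=\R^d$. By (\ref{rho}), $E\wedge K=0$. Fix $0<s<1$. For $0<\mu\le1$ set
$$X^\mu=[\mu U+(1-\mu)B+sK],\qquad\mu'=(1-s/4)\mu .$$
Then $X^\mu\in\cS$ by Proposition~\ref{mink}, and $X^{\mu'}\le X^\mu\le G^3$ since $U$ is star-shaped. The main point is the inequality
\begin{equation}\label{chain}
\Phi(z\vee E\vee X^{\mu'})\le\Phi(z\vee E\vee X^\mu).
\end{equation}

To prove it, put for small $\eta>0$
$$W=[\mu U+(1-\mu)B+sK^{(\eta)}],\qquad z_1=z\vee E\vee X^{\mu'},\qquad z_2=z_1\vee W .$$
By Lemma~\ref{cvx}(i) and Proposition~\ref{mink}, $W\in\cS$ is a sub-solution outside a ball independent of $\eta$. Also $W\uparrow X^\mu$ as $\eta\to0$. In view of (\ref{usc}), inequality (\ref{chain}) follows once we show that $\Phi(z_1)=\Phi(z_2)$ for each fixed $\eta$.

Take $h$ from (\ref{big}) for $D=4(I-\pi)K_\eta$. As $0\in D$, we have $|\pi h|\le\rho$. Define two functions of convex type,
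$$P=[h+B_{6\rho}+3K],\qquad P'=[P+(H\cap B_R)],\qquad R=10\rho+|h| .$$
If $b\in B$ and $|\pi b|\le5\rho$, then $b\in h+B_{6\rho}+(H\cap B_R)$. Hence
\begin{equation}\label{c1}
W\le G^3\le P'\vee E .
\end{equation}
Now let $\xi$ be small and $x\in W_\xi\cap P_\xi$. Write $x=y+sa$ with $y\in\mu U_\xi+(1-\mu)B$ and $a\in K_\eta$. Then
$$y+4a=x+(4-s)a\in h+B_{6\rho}+3K_\xi+D+B_{4\rho}\subset B+4K_\xi .$$
Therefore
$$x=\Bigl(1-\frac s4\Bigr)y+\frac s4(y+4a)\in\mu'U_\xi+(1-\mu')B+sK_\xi .$$
This shows that
\begin{equation}\label{c2}
W\wedge P\le X^{\mu'}\quad\mbox{near infinity}.
\end{equation}

By (\ref{big}), for every $\gamma>0$ some translate of $[(1+\gamma)P]$ majorizes $P'$ near infinity. Lemma~\ref{cvx}(ii) gives $\Phi(P')\le(1+\gamma)^{d-1}\Phi(P)$, and so $\Phi(P')\le\Phi(P)$. By the same lemma, $\Phi$ takes the value $\Phi(P)$ on every element of $\cX$ between $P$ and $P'$, in particular on $(z_i\wedge P')\vee P$. Applying (\ref{add}) twice, we find
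$$\Phi(z_i)=\Phi(z_i\wedge P)+\Phi(z_i\vee P')-\Phi(P'),\qquad i=1,2 .$$
By (\ref{c1}) and (\ref{c2}) the right side does not depend on $i$. This proves (\ref{chain}).

Let $s<\lambda$. For small $\mu$ we have $X^\mu\le G^{2\mu+s}\le z$. Iterating (\ref{chain}) from $\mu=1$ therefore gives $\Phi(z\vee E)\le\Phi(z\vee E\vee[U+sK])$. As $s\to0$, (\ref{usc}) yields
\begin{equation}\label{e1}
\Phi(z\vee E)\le\Phi(z\vee U\vee E).
\end{equation}
It remains to remove $E$. The function $y=(z\vee U)\wedge E$ satisfies $y\wedge G^\lambda=E\wedge G^\lambda=z\wedge E$, because $E\wedge K=0$. By (\ref{add}) and Lemma~\ref{cvx}(ii),
$$\Phi(y)-\Phi(z\wedge E)=\Phi(y\vee G^\lambda)-\Phi(G^\lambda)\ge0 .$$
Adding this to (\ref{e1}) and using (\ref{add}), we obtain (\ref{star}).

\emph{Step 3. Thin shells.} Fix $0<\alpha<1<\beta\le2$ and put
$$\hat Q=\max_{\alpha\le\mu\le1}[\mu Q+(1-\mu)B+B_{1-\alpha}]\in\cS .$$
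Note that $Q\le\hat Q\le G^1$. For $0<\lambda\le1$ consider
$$z=(v\wedge G^\lambda)\vee G^{\alpha\lambda},\qquad\hat z=(\hat Q\wedge G^{\beta\lambda})\vee G^{\alpha\beta\lambda}\le G^2 .$$
For $0<\eta\le M$ the compact set
$$A=G^{\alpha\lambda}_\eta\cup\bigcup_{0\le\mu\le1}\bigl(\mu(Q_\eta\cap G^\lambda_\eta)+(1-\mu)B\bigr)$$
is star-shaped with respect to $B$, and $z\le\eta$ outside it. The terms with $\mu\le\alpha$ lie in $G^{\alpha\lambda}_\eta$. The other terms lie in $G^\lambda_\eta$ and in the interior of $\hat Q_\eta$. Since $B_1\subset K_\eta$ and $\beta>1$, it follows that $\hat z\ge\eta$ near $A$. Thus $A$ separates $z$ from $\hat z$.

Lemma~\ref{sep} with $L=G^2$, together with (\ref{star}), now gives $\Phi(z)\le\Phi(\hat z)$. By (\ref{add}) this reads
\begin{multline*}
\Phi(v\wedge G^\lambda)-\Phi(v\wedge G^{\alpha\lambda})\\
\le\Phi(\hat Q\wedge G^{\beta\lambda})-\Phi(\hat Q\wedge G^{\alpha\beta\lambda})+\Phi(G^{\alpha\beta\lambda})-\Phi(G^{\alpha\lambda}).
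\end{multline*}
Since $G^{\alpha\beta\lambda}\le[\beta G^{\alpha\lambda}]$, Lemma~\ref{cvx}(ii) bounds the last difference by $(\beta^{d-1}-1)\Phi(G^1)$. Sum over $\lambda=1,\alpha,\dots,\alpha^{N-1}$. Using $\Phi\ge0$ and Lemma~\ref{cvx}(ii) again, we get
$$\Phi(v)\le\Phi(\hat Q)+\Phi(G^{\alpha^N})+N(\beta^{d-1}-1)\Phi(G^1).$$
First let $\beta\to1$. Next let $N\to\infty$; then $G^{\alpha^N}\downarrow M\chi_B$, so $\Phi(G^{\alpha^N})\to0$ by (\ref{usc}). Finally let $\alpha\to1$; then $\hat Q\downarrow Q$, and (\ref{usc}) gives (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}
We may assume $c=0$, $\varphi(0)=0$ and $g(0)=0$. Then (\ref{lip}) gives $|g(u)|\le C|u|$ on bounded sets. In Steps 1--3 we prove that $u_+=u_-$ when $u_0$ is continuous and supported in a ball $B_R\subset\R^n$. By Lemma~\ref{ext}, $u_\pm$ are e.s.\ and are integrable in each layer $0<t<T$.

\emph{Step 1. Two uniform estimates.} Fix $r>0$, and let $\bar u$ be the largest e.sub-s.\ with data $\max_{|h|\le2r}u_0(x+h)$. Then $u_+(t,x+h)\le\bar u(t,x)$ for $|h|\le2r$. So for a.e.\ $t$ the essential supremum of $u_+(t,\cdot)$ over a ball $x_0+B_r$ is at most the mean of $\bar u(t,\cdot)$ over it. Put $k=\max_{x_0+B_{4r}}u_0$. Test (\ref{esub}) for $\bar u$ with a function of $x$ that equals $1$ on $x_0+B_r$ and is supported in $x_0+B_{2r}$. We obtain
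$$\esssup_{x_0+B_r}u_+(t,\cdot)\le k+C_r\int_0^t\int_{x_0+B_{2r}}\omega_1((\bar u-k)^+)\,dx\,d\tau,$$
where $\omega_1$ is a common modulus of continuity of $\varphi$ and $g$ on the relevant range. Since $r$ is arbitrary and $u_0$ is uniformly continuous,
\begin{equation}\label{unif}
u_+(t,x)\le u_0(x)+o(1)\quad\mbox{as }t\to0,\mbox{ uniformly in }x .
\end{equation}
For large $|x_0|$ we have $k=0$, and $\bar u\vee0$ is integrable in each layer by Lemma~\ref{ext}(i). Hence $u_+\vee0\to0$ as $|x|\to\infty$, uniformly for bounded $t$.

\emph{Step 2. An enlargement of $u_+$.} Fix $T>0$ and $0<r<1$. Let $\tilde u$ be $u_+\vee0$, extended by zero to $t\le0$. On $\R^{n+1}$ define $y_\pm=(u_\pm\vee0)\chi_{0<t<T}$ and
$$y^r(t,x)=\chi_{t<T+r}\,\sup\{\tilde u(t-\sigma,x-h):\ (\sigma,h)\in\mathbb{Q}^{n+1},\ |\sigma|<r,\ |h|<r\}.$$
These functions vanish for large $|t|$ and tend to zero at infinity. We claim that they are integrable and satisfy (\ref{esub}), for $k\ge0$, in $\R\times\{|x|>R+1\}$. Multiplication by $\chi_{t<T'}$ preserves this inequality, so the claim is clear for $y_\pm$.

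For $y^r$ it suffices to check the inequality for a finite maximum of translates of $\tilde u$. Order them so that $\sigma_1\le\sigma_2\le\dots$, and let $f_i$ be the maximum of the first $i$, with $f_0=0$. For $t>\sigma_i$ the function $f_i$ satisfies (\ref{esub}), being a maximum of e.sub-s. For $t<\sigma_i$ it equals $f_{i-1}$. As $t\downarrow\sigma_i$, the difference $f_i-f_{i-1}$ tends to zero in $L^1_{loc}(\{|x|>R+1\})$. Split a test function by a smoothed step at $t=\sigma_i$, and use the inequality for $f_{i-1}$ on the earlier part and that for $f_i$ on the later part. The extra term vanishes in the limit, and the inequality follows by induction.

For $k>0$ the function $(y^r-k)^+$ has compact support. Test its inequality with a fixed smooth cut-off $\zeta(x)$ vanishing on $B_{R+2}$. This bounds $\int\zeta(y^r-k)^+dx$ uniformly in $t$ and $k$. So $y^r\in L^1$, and the claim is proved.

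Moreover,
\begin{equation}\label{yr}
y^r\downarrow y_+\quad\mbox{a.e. as }r\to0 .
\end{equation}
Indeed, let $y^0\ge y_+$ be the limit, and take $w_\eps$ from Lemma~\ref{ext}(ii). By (\ref{unif}), if $r$ is small, $0<\sigma<2r$ and $|h|<r$, then $u_+(t+\sigma,x+h)$ is an e.sub-s.\ with data $u_0+\eps/2$. Hence $y^0(t+r,x)\le y^r(t+r,x)\le w_\eps(t,x)\vee0$ in $\Pi$. Letting $r\to0$ and then $\eps\to0$ gives (\ref{yr}).

\emph{Step 3. Comparison of the lost masses.} Let $y$ be one of $y_\pm,y^r$. For smooth cut-offs $\zeta(x)$ vanishing on $B_{R+2}$ put
$$\Psi(y,\zeta)=\int_{\R^{n+1}}\bigl(\varphi(y)\cdot\nabla\zeta+g(y)\Delta\zeta\bigr)dt\,dx,\qquad\Psi(y)=\inf_\zeta\Psi(y,\zeta).$$
By (\ref{esub}) with $k=0$, we have $\Psi(y,\zeta')\le\Psi(y,\zeta)$ if $\zeta'\le\zeta$. So $\Psi(y,\zeta)\to\Psi(y)$ when $\zeta$ vanishes on larger and larger balls.

Take $d=n+1$ and $F(u)=(u,\varphi(u))$. Consider the random function $\mathbf y=y(t,x+h)$, where $h$ has a smooth even density $\psi$ supported in $B_{r/4}$. For $|x|>R+2$ and $k\ge0$,
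$$\div_{t,x}\av{F(\mathbf y\vee k)}\le\Delta\psi*(g(y)-g(k))^+\le|\Delta\psi|*g(y),$$
with convolution in $x$. By (\ref{lip}), $g(y)\in L^1(\R^{n+1})$; this is the only use of that condition. Hence $\mathbf y\in\cX$. With $\zeta_l(x)=\zeta(x/l)$ we find
$$\Phi(\mathbf y)=\lim_{l\to\infty}\int\varphi(y)\cdot\nabla(\psi*\zeta_l)\,dt\,dx=\Psi(y),$$
because the term with $g(y)$ is $O(l^{-2})$.

If $y_+\not\equiv0$, then for small $\eta$ the closed $r/4$-neighbourhood of the essential support of $\chi_{y_+>\eta}$ separates $\mathbf y_-$ from $\mathbf y^r$ at level $\eta$. Theorem~\ref{thm} gives $\Psi(y_-)\le\Psi(y^r)\le\Psi(y^r,\zeta)$. By (\ref{yr}),
\begin{equation}\label{lost}
\Psi(y_-)\le\Psi(y_+).
\end{equation}
This is trivially true also when $y_+\equiv0$.

The largest and smallest e.s.\ of the reflected problem are $-u_-$ and $-u_+$. Let $\Psi'$ and $y'_\pm$ be the corresponding objects; they also satisfy (\ref{lost}). We have $\varphi(u)=\varphi(u\vee0)+\varphi(u\wedge0)$, and likewise for $g$. So the equations for $u_\pm$ give, for a.e.\ $T$ and all integers $l\ge1$,
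\begin{multline*}
\int(u_+-u_-)(T,x)(1-\zeta_l)dx\\
=\Psi(y_-,\zeta_l)-\Psi(y_+,\zeta_l)+\Psi'(y'_-,\zeta_l)-\Psi'(y'_+,\zeta_l).
\end{multline*}
The limit of the right side as $l\to\infty$ is nonpositive. Since $u_+\ge u_-$, we conclude that $u_+=u_-$.

\emph{Step 4. General data.} Let $u,v,w_0$ be as in the theorem. Choose a continuous compactly supported $\tilde w_0$ with $\|\tilde w_0-w_0\|_1\le\delta$. By Step~3 its e.s.\ $\tilde w$ is both the largest e.sub-s.\ and the smallest e.super-s. Inequality (\ref{stab}) and its reflected form give, for a.e.\ $t$,
\begin{align*}
\int(u-v)^+dx&\le\int(u-\tilde w)^+dx+\int(\tilde w-v)^+dx\\
&\le\int\bigl((u_0-w_0)^++(w_0-v_0)^+\bigr)dx+2\delta .
\end{align*}
The last integrand equals $(u_0-v_0)^+$, because $w_0$ lies between $u_0$ and $v_0$. Letting $\delta\to0$ proves (\ref{contr}). \qed

\subsection{Proof of Theorem~\ref{th2}}
It is enough to treat $n=2$. For $n>2$, add zero flux components and multiply the functions $u_0,u,v$ below by $\chi_{[0,1]^{n-2}}(x_3,\dots,x_n)$.

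Put $a_0=1$ and choose $a_j>0$, $j\ge1$, successively so that
$$a_j\le4^{-j-2}a_{j-1},\qquad\Theta(a_j)\le2^{-j}a_ja_{j-1}.$$
Let $e_j=(1,0)$ for odd $j$ and $e_j=(0,1)$ for even $j$. Set $\varphi(0)=0$ and $\varphi(a_j)=\sum_{i\ge j}2^{-i}e_i$ for $j\ge1$. Let $\varphi$ be affine on each $[a_{j+1},a_j]$, $j\ge1$, and constant on $(-\infty,0]$ and on $[a_1,\infty)$. It is continuous, and its components are nondecreasing. On $(a_{j+1},a_j)$ we have $\varphi'=s_je_j$ with $0<s_j\le1/a_j$.

With $l_j=2/a_j$, define $R_0=\emptyset$ and, for $j\ge1$ and $0\le t\le1$,
$$R_j(t)=\{x:\ s_jt-l_j<x\cdot e_j<0,\ \ -l_{j-1}<x\cdot e_{j+1}<0\}.$$
Then $R_{j-1}(0)\subset R_j(t)\subset R_j(0)$, and these rectangles exhaust $\Omega=(-\infty,0)^2$. Put
$$u(t,\cdot)=\sum_{j\ge1}(a_j-a_{j+1})\chi_{R_j(t)}\quad\mbox{for }t<1,\qquad u=0\quad\mbox{for }t\ge1,$$
and $u_0=u(0,\cdot)$. Then $u_0\to0$ at infinity and $\int\Theta(u_0)dx\le\sum_j\Theta(a_j)l_jl_{j-1}\le4$. Each function $\chi_j=\chi_{R_j(t)}\chi_{t<1}$ satisfies $(\partial_t+s_je_j\cdot\nabla)\chi_j\le0$. The left side of (\ref{esub}) is a combination of these expressions with nonnegative coefficients. So $u$ is an e.sub-s.

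We now construct an e.super-s.\ $v$ in which the rectangles are erased one after another, starting from infinity. Put $\sigma_j=2^{-j-2}/a_j$ and $t_j=\sum_{i\ge j}l_{i-1}/\sigma_i$. Since $l_{i-1}/\sigma_i\le2^{-i-1}$, we have $t_1\le1/2$ and $t_j\downarrow0$. Let $v=a_1$ outside $\Omega$, and $v=0$ in $\Omega$ for $t\ge t_1$. For $t_{j+1}\le t<t_j$ and $x\in\Omega$ let
$$v(t,x)=\begin{cases}
u_0(x),&x\in R_{j-1}(0),\\
a_j,&x\in R_j(0)\setminus R_{j-1}(0)\mbox{ and }x\cdot e_{j+1}>\sigma_j(t-t_j),\\
0,&\mbox{otherwise}.
\end{cases}$$
This function is continuous in $t$ with values in $L^1_{loc}$, and $(u_0-v)^+\to0$ in $L^1_{loc}$ as $t\to0$. It is nondecreasing in $x_1$ and $x_2$. Hence its stationary jumps contribute nonnegative measures to $(v\wedge k)_t+\div\varphi(v\wedge k)$. So does the moving jump, provided that $\varphi(k)\cdot e_{j+1}\ge\sigma_jk$ for $0\le k\le a_j$. This holds, because for $a_{i+1}\le k\le a_i$ with $i\ge j$
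$$\varphi(k)\cdot e_{j+1}\ge2^{-i-2}\ge\sigma_ja_i .$$
Thus $v$ is an e.super-s. For $1/2<t<1$ and $x\in R_1(t)$ we get $u_-\le v=0$ and $u_+\ge u=a_1$. By Lemma~\ref{ext}(ii), $u_-$ and $u_+$ are two different e.s. \qed

\section{Conclusion}
For conservation laws, Theorems~\ref{th1} and~\ref{th2} settle the question of uniqueness for integrable data with no assumption on the continuous flux. In the parabolic case we do not know whether condition (\ref{lip}) can be removed. It excludes, for instance, $g(u)=|u|^{m-1}u$ with $0<m<1$ when $c=0$. The periodic comparison principle of \cite{Pa} needs no such condition. We also leave open whether the constant $c$ in Theorem~\ref{th1} can be replaced by an arbitrary periodic function.

\end{document}
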